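\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Torus}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\mom}[2]{\lVert #1\rVert_{L^1_{#2}}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Div}{Div}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1:} #2\par\nopagebreak}

\title[Partial Regularity for the Boltzmann Equation]{Partial Regularity for the Three-Dimensional Boltzmann Equation in a Thermal Bath}
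\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A partial regularity theorem is proved for the spatially inhomogeneous hard-sphere Boltzmann equation in three dimensions, coupled to an arbitrarily weak thermal bath. The bath consists of a Fokker--Planck operator and a jump operator which brakes fast particles. The latter needs to act only above an arbitrarily large speed. For every initial datum of finite mass, energy and entropy, there is a global renormalized solution which is locally bounded and H\"older continuous outside a closed subset of space-time of dimension less than four. The bound on the dimension tends to $23/6$ as the braking becomes steeper. We assume no smallness, no symmetry and no bound on the hydrodynamic fields. The proof is a De Giorgi iteration for the nonlinear equation, in which each barrier is built from the velocity distribution of the particles that exceed the previous one.
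\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The subject of this paper is the Boltzmann equation for a gas of hard spheres in contact with a thermal bath,
\begin{gather}\label{eq:main}
[\partial_t+v\cdot\nabla_x]f=\L f+Q(f,f),\\
\L f:=\nu\,\nabla_v\cdot(\nabla_vf+vf)+\J f,\qquad
\J f:=\int K(t,x,v,w)\,[\mu(v)f(w)-\mu(w)f(v)]\,dw.\nonumber
\end{gather}
Here $t>0$, $x\in\Torus^3$, $v\in\R^3$, and $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. The collision operator is
\[
Q(f,f)=\iint_{\R^3\times\Sph^2}|v-v_*|\,(f'f'_*-ff_*)\,d\omega\,dv_*,\qquad
v',v'_*=\frac{v+v_*}{2}\pm\frac{|v-v_*|}{2}\,\omega,
\]
with the usual abbreviations $f_*=f(v_*)$, $f'=f(v')$, $f'_*=f(v'_*)$. The constant $\nu$ is positive. The kernel $K$ is measurable and symmetric in $v$ and $w$, and for some $q\ge0$ and $\kappa\ge1$ it obeys
\begin{equation}\label{eq:K}
\one_{\{|w|\le1\}}\big(\kappa^{-1}\jp{v}^q-\kappa\big)_+\le K(t,x,v,w)\le\kappa\big(\jp{v}^q+\jp{w}^q\big),
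\qquad \jp{v}:=\sqrt{1+|v|^2}.
\end{equation}

The operator $\L$ describes a jump-diffusion in detailed balance with $\mu$. It conserves mass and dissipates the entropy relative to $\mu$. With $K=0$, which \eqref{eq:K} allows when $q=0$, equation \eqref{eq:main} is the Fokker--Planck--Boltzmann equation. We use the jumps only to slow down fast particles. The constant $\nu$ may be as small as one likes, and $K$ may vanish on an arbitrarily large ball of velocities.

It is a basic open question whether large solutions of the inhomogeneous Boltzmann equation stay bounded, with or without a bath. DiPerna and Lions constructed global renormalized solutions, first with velocity diffusion \cite{dl88} and then without it \cite{dl89}. The only information on the size of these solutions comes from the mass, the energy and the entropy, and it does not make $Q(f,f)$ integrable. Velocity diffusion does not improve the scaling. The principal part of \eqref{eq:main} is invariant under $f\mapsto\lambda^6f(\lambda^2t,\lambda^3x,\lambda v)$, which multiplies the mass by $\lambda^{-6}$, so the problem is supercritical. For very hard potentials and no bath, singularities are now known to form (Bedrossian, Chen, Gualdani, Ji, Vicol, and Yang \cite{bcgjvy} for the Landau equation, and Jiang, Shao, Wei, Zhang, and Zhou \cite{jswzz} for the Boltzmann equation).

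Global bounds have been obtained in perturbative regimes and in settings with additional structure. For equations with a bath, see Li and Matsumura \cite{lm} and Fr\"ohlich and Gang \cite{fg}, as well as Evans and Pilakoutas \cite{ep}, who require the self-collisions to be weak in terms of a pointwise bound on the data. Zhu \cite{zhu} has proved unconditional bounds for hard spheres in one space dimension. Golding and Henderson \cite{gh} have constructed global smooth solutions of the Landau--Fermi--Dirac equation, where the exclusion principle bounds $f$.

Otherwise the large-data theory is conditional. De Giorgi's method \cite{dg} gives H\"older continuity for linear kinetic equations with rough coefficients, as was shown by Golse, Imbert, Mouhot, and Vasseur \cite{gimv} for local diffusions, and by Imbert and Silvestre \cite{is20} and Stokols \cite{stokols} for nonlocal ones. This theory led to the smoothness theorem of Imbert and Silvestre \cite{is22} for the non-cutoff Boltzmann equation, which assumes pointwise bounds on the mass, energy and entropy densities. See Golding, Henderson, and Silvestre \cite{ghs} for another continuation criterion. The theorem of Stokols allows an unbounded source term, provided it lies in $L^p$ with $p$ large. Our starting point is to ask what remains of De Giorgi's method when the source term is $Q(f,f)$ and nothing is assumed about it.

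For the Navier--Stokes equations, the corresponding question is answered by the partial regularity theory of Scheffer \cite{scheffer} and Caffarelli, Kohn, and Nirenberg \cite{ckn}, which Vasseur \cite{vasseur} recast as a De Giorgi iteration. Golse, Gualdani, Imbert, and Vasseur \cite{ggiv} proved a result of this kind for the space-homogeneous Landau equation. We are not aware of any such result for an inhomogeneous Boltzmann equation in three dimensions. It does not seem to have been known that a large solution is bounded on even one open set, once its local existence time has passed.

We write $\T:=\partial_t+v\cdot\nabla_x$. Let $f\ge0$ have bounded mass, energy and entropy, with $\jp v^{q+2}f$ and $|\nabla_v\sqrt f|^2$ integrable on bounded time intervals. We call $f$ a \emph{renormalized solution} with datum $f_0$ if its mass equals that of $f_0$ and if, for each of the functions $b(z)=\eps^{-1}\log(1+\eps z)$ with $\eps>0$,
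\begin{equation}\label{eq:renorm}
(\T-\nu\Delta_v)b(f)\ge-\nu b''(f)|\nabla_vf|^2+b'(f)\big[\nu\nabla_v\cdot(vf)+\J f+Q(f,f)\big]
\end{equation}
in the sense of distributions, with initial value $b(f_0)$. The inequality allows for a defect measure, as in Alexandre and Villani \cite{av}.

A point $(t,x)$ is \emph{regular} if it has a neighborhood $\mathcal O$ such that, on $\mathcal O\times\R^3$, the function $f$ is locally H\"older continuous, solves \eqref{eq:main} in the sense of distributions, and satisfies $f\le G(v)$ for some bounded $G$ with $\jp v^3G\in L^1(\R^3)$. In particular, the mass, energy and entropy densities are bounded on $\mathcal O$. The remaining points of $(0,\infty)\times\Torus^3$ form the \emph{singular set} $\Sigma$, which is relatively closed.

We prove the following.

\begin{theorem}[Main theorem]\label{thm:main}
For every $d\in(23/6,4)$ there is a number $m=m(d)$ with the following property. Let $\nu>0$, and let $K$ satisfy \eqref{eq:K} with $q\ge m$. Then for every $f_0\ge0$ with
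\[
\iint_{\Torus^3\times\R^3}f_0\,\big(1+|v|^2+|\log f_0|\big)\,dv\,dx<\infty,
\]
equation \eqref{eq:main} has a global renormalized solution whose singular set has Hausdorff dimension at most $d$. In particular, the regular points form an open set of full measure.

More precisely, each compact subset of $\Sigma$ can be covered by $O(r^{-d})$ balls of radius $r$ as $r\to0$.
\end{theorem}

The conclusion holds for every limit of the approximation scheme in Lemma~\ref{lem:approx}. It follows from a local criterion, Proposition~\ref{prop:DG}: if
\begin{equation}\label{eq:small}
\int_{\B_r}\int_{\R^3}\Big(|\nabla_v\sqrt f|^2+\jp v^mf\Big)\,dv\,dx\,dt\le r^d
\end{equation}
on a small space-time ball $\B_r$, then $f$ is bounded on the half ball. This criterion is valid for all $q\ge0$, so it applies to the Fokker--Planck--Boltzmann equation itself. The assumption $q\ge m$ serves only to make $\jp v^mf$ integrable in $(t,x,v)$. When $K=0$, the theorem therefore holds whenever the approximations have bounded $m$-th moments in this integrated sense.

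The theorem has several limitations. It says nothing when $\nu=0$, and we do not know whether $\Sigma$ can be nonempty. Scaling suggests that the right exponent is $3$ rather than $23/6$. Our proof gives $m=2400/(d-23/6)$, which we have not tried to optimize.

The first lemma in \cite{stokols} combines an energy inequality for truncations, an averaging lemma, and a nonlinear recursion. We keep this outline, with three changes. First, we subtract a barrier $G(v)$ from $f$ and observe that the excess satisfies a Boltzmann equation of its own, up to errors which are linear in the excess. It thus has its own entropy inequality, in which the quadratic term has a good sign. Truncated entropies have been used in De Giorgi iterations by Goudon and Vasseur \cite{gv} and in \cite{ggiv}. Second, we replace the averaging lemma by Serre's compensated integrability \cite{serre}, which asks only that the collisions conserve mass and momentum.

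The third change is the main one. A cloud of mass $r^4$, of width $r^{3/2}$ in $x$ and $r^{1/2}$ in $v$, survives the diffusion for a time $r$ and is compatible with \eqref{eq:small}. Its height is $r^{-2}$. A barrier of fixed shape and of that height would be overrun by the quadratic term in a time $r^2$. The barrier must therefore be tall only at the velocities where such clouds are present. We show that most of the excess moves as if it did not collide, so that it spreads out in space, and we build the next barrier from its velocity distribution.

The paper is arranged as follows. Section~\ref{sec:prelim} collects the preliminary lemmas, including the entropy inequality. Section~\ref{sec:flight} proves that the excess spreads, and Section~\ref{sec:DG} carries out the iteration. Section~\ref{sec:holder} constructs the solution and proves Theorem~\ref{thm:main}.

The letters $c$ and $C$ denote positive constants depending only on $\nu$, $\kappa$, $q$ and $d$. We call such constants universal. Balls of $\R\times\R^3$ are written $\B$, and $\int_\B$ is an integral in $(t,x)$. For a function of $v$ we set
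\[
\mom Fj:=\int\jp v^j|F|\,dv,\qquad I(F):=\int|\nabla_v\sqrt F|^2\,dv .
\]

\section{Preliminary Lemmas}\label{sec:prelim}

Our estimates must apply to approximate solutions. From now until the end of Section~\ref{sec:DG}, we therefore let $Q$ have the kernel
\begin{equation}\label{eq:B}
B=\beta\big(t,x,|v|^2+|v_*|^2\big)\,|v-v_*|,
\end{equation}
where $\beta$ is any measurable function with values in $[0,1]$. No constant depends on $\beta$. By a \emph{strong solution} we mean a function $f\ge0$ which lies below a Gaussian in $v$, locally uniformly in $(t,x)$, has $\T f,\nabla_v^2f\in L^2_{\rm loc}$, and satisfies \eqref{eq:main} almost everywhere.

Recall that $Q(F,F)$ is orthogonal to $1$, $v$ and $|v|^2$, and that
\begin{equation}\label{eq:H}
-\int Q(F,F)\log F\,dv\ge D(F):=\iiint B\,\Big(\sqrt{F'F'_*}-\sqrt{FF_*}\Big)^2d\omega\,dv_*\,dv .
\end{equation}
The bath satisfies, for $F\ge0$,
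\begin{equation}\label{eq:bath}
\int\jp v^2\L F\,dv\le-c\mom F{q+2}+C\mom F0,\qquad \mom{\J F}1\le C\mom F{q+1}.
\end{equation}
Both bounds follow from \eqref{eq:K}. For the first, note that the adjoint of $\L$ maps $\jp v^2$ to the function $\nu(6-2|v|^2)+\int K\mu(w)(|w|^2-|v|^2)\,dw$.

The first lemma concerns the untruncated gain term
\[
Q^+(F,G):=\iint|v-v_*|\,F'_*G'\,d\omega\,dv_*,
\]
which is symmetric in $F$ and $G$. Its third part counts the collisions which are balanced by their inverses. These are the collisions that the dissipation $D$ does not see.

\begin{lemma}\label{lem:gain}
The following bounds hold for nonnegative functions on $\R^3$.
\begin{enumerate}[(i)]
\item For $j\ge1$, $\ \mom{Q^+(F,G)}{j-1}\le C_j\big(\mom Fj\mom G0+\mom F0\mom Gj\big)$.
\item $\norm{Q^+(F,G)}_{L^{16/15}}\le C\mom F1\norm{\jp vG}_{L^{16/15}}$.
\item If $g(v)\le Ae^{-(|v|-R)_+}$ with $R\ge1$, then
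\[
\iiint|v-v_*|\min(gh_*,h'h'_*)\,d\omega\,dv_*\,dv\le CRA^{2/3}\Big(\int h^{2/3}\,dv\Big)^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\int Q^+(F,G)\psi=\iiint|v-v_*|F_*G\,\psi(v')$. This gives (i), because $|v'|\le|v|+|v_*|$.

For (ii), fix $v_*$ and write $v=v_*+\rho e$ with $|e|=1$. Then $v'=v_*+a\rho e'$, where $e'$ is a unit vector and $a=e\cdot e'$. When $\omega$ is uniform on the sphere, $a$ has density $2a$ on $[0,1]$ and $e'$ is uniform on the circle $\{e\cdot e'=a\}$. Averaging over these circles is a contraction of $L^{16}(\Sph^2)$, and dilation by $a$ multiplies the $L^{16}(\R^3)$ norm by $a^{-3/16}$. Hence $\norm{\int\psi(v')\,d\omega}_{L^{16}_v}\le C\norm\psi_{L^{16}}$, and (ii) follows by duality.

For (iii) we use Carleman's coordinates \cite{carleman}. With $v_*$ fixed, put $v'=v_*+y$ and $v'_*=v_*+z$. Then $v=v_*+y+z$ and
\begin{equation}\label{eq:carleman}
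|v-v_*|\,d\omega\,dv=4\,\delta(y\cdot z)\,dy\,dz .
\end{equation}
Moreover
\[
\min(gh_*,h'h'_*)\le(gh_*)^{2/3}(h'h'_*)^{1/3}\le\frac12(gh_*)^{2/3}\Big(\frac{|y|}{|z|}(h')^{2/3}+\frac{|z|}{|y|}(h'_*)^{2/3}\Big).
\]
By the symmetry between $y$ and $z$, the integral in (iii) is at most
\[
4\iint h(v_*)^{2/3}\,h(v_*+y)^{2/3}\Big(\int_{y^\perp}g(v_*+y+z)^{2/3}\,\frac{dz}{|z|}\Big)\,dy\,dv_* .
\]
In the inner integral, the disc $|z|\le R$ contributes at most $2\pi RA^{2/3}$. The rest contributes at most $CRA^{2/3}$, since the integral of $g^{2/3}$ over any plane is at most $CR^2A^{2/3}$.
\end{proof}

The next lemma takes the place of an averaging lemma. Its hypothesis involves only the mass and momentum of $\T h$, so it is blind to the collision operator. Estimate \eqref{eq:serre} comes from Serre's inequality, and \eqref{eq:morawetz} is a Morawetz estimate in the form used by Lions and Perthame \cite{lp}.

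\begin{lemma}\label{lem:conservation}
Let $h(t,x,v)\ge0$ be compactly supported in $(t,x)\in\R^4$ and bounded by a Gaussian in $v$. Suppose that $\int(1,v)\,\T h\,dv$ has norm at most $N$ in $L^1(\R^4)$. Then $\iint h(t)\,dv\,dx\le N$ for almost every $t$, and
\begin{align}
\int_{\R^4}\Big(\int h^{2/3}\,dv\Big)^2&\le CN^{4/3},\label{eq:serre}\\
\int_{\R^4}\int h^{17/15}\,dv&\le CN^{8/15}\Big(\int_{\R^4}I(h)\Big)^{3/5}.\label{eq:higher}
\end{align}
Furthermore, for every $(t_0,x_0,v_0)$ and every $\rho>0$,
\begin{equation}\label{eq:morawetz}
\int_{\R^4}\int\Big\langle\frac{x-x_0-(t-t_0)v_0}{\rho}\Big\rangle^{-3}|v-v_0|^2\,h\,dv\le C\rho\jp{v_0}N .
\end{equation}
\end{lemma}

\begin{proof}
The $4\times4$ matrix $T=\int(1,v)\otimes(1,v)\,h\,dv$ is symmetric, positive semidefinite, bounded and compactly supported, and $\norm{\Div T}_{L^1}\le N$. The first component of $\Div T$ gives the bound on the mass. For such a matrix field, Serre's inequality \cite[Theorem 2.3]{serre} states that
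\[
\int_{\R^4}(\det T)^{1/3}\le C\norm{\Div T}_{L^1}^{4/3}.
\]
At a point where $M=\int h\,dv>0$ we have $\det T=M^4\det\Theta$, where $\Theta$ is the covariance matrix of $h/M$. A probability density $F$ with mean zero and identity covariance satisfies $\int F^{2/3}\le(\int\jp v^2F)^{2/3}(\int\jp v^{-4})^{1/3}\le C$. An affine change of variables then gives $\int h^{2/3}\,dv\le CM^{2/3}(\det\Theta)^{1/6}=C(\det T)^{1/6}$. This proves \eqref{eq:serre}.

By H\"older's inequality and the Sobolev inequality $\norm h_{L^3_v}\le CI(h)$,
\[
\int h^{17/15}\,dv\le\Big(\int h^{2/3}\,dv\Big)^{4/5}\Big(\int h^3\,dv\Big)^{1/5}\le C\Big(\int h^{2/3}\,dv\Big)^{4/5}I(h)^{3/5}.
\]
We obtain \eqref{eq:higher} from \eqref{eq:serre} and H\"older's inequality in $(t,x)$.

Finally, let $y=x-x_0-(t-t_0)v_0$ and $\Psi(t,x)=\sqrt{\rho^2+|y|^2}$. Then $|\nabla_{t,x}\Psi|\le\jp{v_0}$ and $\T^2\Psi\ge\rho^{-1}\jp{y/\rho}^{-3}|v-v_0|^2$. So \eqref{eq:morawetz} follows from $\iint h\,\T^2\Psi=-\int\nabla_{t,x}\Psi\cdot\Div T$.
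\end{proof}

We now define the barriers. They play the part of the soft cutoffs of \cite{ccv} and \cite{stokols}. As in the scheme of Kaniel and Shinbrot \cite{ks}, they must also dominate their own gain term.

Fix a radius $r\le1/2$. Let $\varphi$ be the multiple of $e^{-\jp v}$ with integral one, and let $\varphi_\sigma=\sigma^{-3}\varphi(\cdot/\sigma)$. For $0<\sigma\le1$ define
\[
\Cone_\sigma:=\big\{G\in C^2(\R^3):\ G\ge0,\ |\nabla G|\le G/\sigma,\ \Delta G\le G/\sigma^2\big\},
\qquad [G]:=r\mom G3+r^2\mom Gq .
\]
The set $\Cone_\sigma$ is a convex cone which grows as $\sigma$ decreases. It contains $\varphi_\sigma*F$ for every integrable $F\ge0$, and $[\varphi_\sigma*F]\le C[F]$. Put $P_0:=\varphi/(8[\varphi])$, so that $P_0\in\Cone_1$ and $P_0\ge c\varphi/r$.

For $0<\theta\le1$, a \emph{$(\sigma,\theta)$-barrier} is a function $G\in\Cone_\sigma$ such that
\begin{equation}\label{eq:barrier}
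G\ge P_0,\qquad [G]\le1,\qquad Q^+(G,G)\le\frac{C_0}{\theta r}\jp vG .
\end{equation}
The universal constant $C_0$ is fixed by the next proof.

\begin{lemma}\label{lem:barrier}
If $P\in\Cone_\sigma$, $P\ge P_0$ and $[P]\le1/2$, then there is a $(\sigma,\theta)$-barrier $G\ge P$ with $[G]\le(1+\theta)[P]$.
\end{lemma}

\begin{proof}
Let $W(G)=\jp v^{-1}Q^+(G,G)$. By Lemma~\ref{lem:gain}(i), $[\varphi_\sigma*W(G)]\le C_1r^{-1}[G]^2$ for a universal $C_1$. The map
\[
G\mapsto P+\frac{\theta r}{2C_1}\,\varphi_\sigma*W(G)
\]
is order preserving, and it preserves the condition $[G]\le(1+\theta)[P]$. Its iterates starting from $P$ increase to a fixed point $G$, which lies in $\Cone_\sigma$. Since $Q^+$ commutes with translations, $W(G)(v+y)\ge e^{-3|y|/\sigma}W(G)(v)$. Therefore $W(G)\le C\varphi_\sigma*W(G)\le C_0G/(\theta r)$.
\end{proof}

The last lemma of this section is our substitute for the energy inequality. It says that the part of $f$ above a barrier behaves like a gas of its own, whose dissipation is almost linear in its size.

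\begin{lemma}[Entropy Inequality]\label{lem:entropy}
Let $f$ be a strong solution in $\B_r$ which satisfies \eqref{eq:small}, with $m\ge4$ and $d\ge1$. Let $G$ be a $(\sigma,\theta)$-barrier with $\sigma^2\ge r$. Let $\B'\subset\B\subset\B_{3r/4}$ be concentric balls, with the radii of $\B$ and $\B'$ differing by $\theta r$. Suppose that
\[
\int_\B\int f\,\one_{\{f>G\}}\,dv\le U
\]
for some $U\in(0,1/3]$, and set $\lambda:=\theta^{-1}U^{-4/m}\log(1/U)$.

Then there is a function $H>0$, with the regularity and decay of a strong solution, such that $f\le H+(1+\theta)G$ and
\begin{equation}\label{eq:Heq}
\T H=\nu\Delta_vH+Q(H,H)+S,
\end{equation}
where
\begin{gather}
\int_{\B'}\mom H4\le C\lambda U,\qquad
\int_{\B'}\Big(\mom Hq+\mom S1+D(H)+I(H)\Big)\le C\lambda\frac Ur,\label{eq:ent1}\\
\int_{\B'}I(H)\le C\lambda\Big(r^d+\frac U{\sigma^2}\Big).\label{eq:ent2}
\end{gather}
\end{lemma}

\begin{proof}
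\step{1}{Higher integrability of $f$}

Let $\chi_0(t,x)$ be a cutoff supported in $\B_r$ and equal to $1$ on $\B_{3r/4}$, with gradient at most $C/r$. Testing \eqref{eq:main} with $\chi_0\jp v^2$ and using \eqref{eq:bath} and \eqref{eq:small}, we find $\int\chi_0\mom f{q+2}\le Cr^{d-1}\le C$. By \eqref{eq:bath} again, Lemma~\ref{lem:conservation} applies to $\chi_0f$ with $N=C$. Thus $\int_\B\int f^{17/15}\le C$. Since also $\int_\B\mom f4\le1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:Lp}
\norm{\jp v^{3/2}f}_{L^{16/15}(\B\times\R^3)}\le C .
\end{equation}

\step{2}{The equation for the excess}

Define $\Phi$ by $\Phi(0)=0$ and $\Phi'(z)=\min\{1,(z-1)_+/\theta\}$. With $z=f/G$, set
\[
h=G\,\Phi(z),\qquad \zeta=\Phi'(z),\qquad \xi=z\Phi'(z)-\Phi(z),\qquad E=\{f>G\}.
\]
The functions $h$, $\zeta$ and $\xi$ vanish outside $E$. Because $G\ge P_0$, the set $E$ is bounded in $v$, locally uniformly in $(t,x)$. We have
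\[
0\le\zeta\le1,\qquad 0\le\xi\le2,\qquad h=\zeta f-\xi G,\qquad 0\le f-h\le(1+\theta)G\le2G .
\]
By the chain rule and the convexity of $\Phi$,
\[
\T h=\zeta\,\T f,\qquad \nabla_vh=\zeta\nabla_vf-\xi\nabla G,\qquad \Delta_vh\ge\zeta\Delta_vf-\xi\Delta G .
\]
For the integral operators we use $f\le h+2G$ in the gain terms and $\zeta f\ge h$ in the loss terms. This gives
\begin{align*}
\zeta\,\L f&\le\L h+\nu\xi\,\nabla\cdot(\nabla G+vG)+C\one_E\jp v^q\mu\,\mom Gq,\\
\zeta\,Q(f,f)&\le Q(h,h)+4Q^+(G,h)+4\,\one_EQ^+(G,G).
\end{align*}
Note that $\jp v^q\mu\,\mom Gq\le Cr^{-2}\varphi\le CG/r$. Since $G\in\Cone_\sigma$ with $\sigma^2\ge r$, and by \eqref{eq:barrier}, each term containing $\xi$ or $\one_E$ is at most $C(\theta r)^{-1}\jp vf\one_E$.

Now let $H:=h+U\mu$. Then $f\le H+(1+\theta)G$. Since $\L\mu=0$ and $Q(\mu,\mu)=0$, we have $\L H=\L h$ and $Q(h,h)\le Q(H,H)+C\jp v(h+\mu\mom h1)$. Consequently
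\begin{equation}\label{eq:sub}
\T H=\L H+Q(H,H)+S_1-S_2,
\end{equation}
where $S_2\ge0$ and
\[
S_1=\frac C{\theta r}\jp vf\one_E+4Q^+(G,h)+C\jp v\mu\,\mom h1 .
\]

\step{3}{Energy and entropy}

By H\"older's inequality and \eqref{eq:small}, $\int_\B\mom{f\one_E}4\le U^{1-4/m}$. This proves the first bound in \eqref{eq:ent1}, even on $\B$. Let $F=\jp vf\one_E+\theta rS_1$. Using Lemma~\ref{lem:gain}(i) and (ii), the bound $\mom G3\le1/r$, and \eqref{eq:Lp}, we get
\begin{equation}\label{eq:F}
\int_\B\mom F2\le CU^{1-4/m},\qquad \norm F_{L^{16/15}(\B\times\R^3)}\le C .
\end{equation}
For the last term of $S_1$ we used that $\mom h1\le C\norm{\jp v^{3/2}f}_{L^{16/15}_v}$.

Let $\chi$ be a cutoff supported in $\B$ and equal to $1$ on $\B'$, with gradient at most $C/(\theta r)$. Test \eqref{eq:sub} with $\chi\jp v^2$. The quadratic term drops out, and \eqref{eq:bath} yields
\begin{equation}\label{eq:energy}
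\int_{\B'}\Big(\mom H{q+2}+\mom{S_1}2+\mom{S_2}2\Big)\le\frac C{\theta r}\int_\B\Big(\mom F2+\mom H3\Big)\le C\lambda\frac Ur .
\end{equation}

Next we test \eqref{eq:sub} with $\chi\ell$, where $\ell=\log\big(H/(U\mu)\big)\ge0$. We have $\ell\,\T H=\T(H\ell-h)$ and $0\le H\ell-h\le h\ell$. The symmetry of $K$ gives $\int\ell\,\J H\,dv\le0$, and
\[
\int\ell\,\nabla_v\cdot(\nabla_vH+vH)\,dv=-\int\frac{|\nabla_vH+vH|^2}H\,dv\le-4I(H)+6\mom H0 .
\]
With \eqref{eq:H}, it follows that
\begin{equation}\label{eq:entropy}
\int_{\B'}\big(4\nu I(H)+D(H)\big)\le CU+\frac C{\theta r}\int_\B\int F\ell\,dv .
\end{equation}
Now $\ell\le C\jp v^2\log(1/U)+\log_+(U^{16}H)$. Since $(\log_+z)^{16}\le Cz$, the last term has norm at most $CU$ in $L^{16}(\B\times\R^3)$. By \eqref{eq:F}, the right side of \eqref{eq:entropy} is thus at most $C\lambda U/r$.

Equation \eqref{eq:Heq} holds with $S=S_1-S_2+\J H+\nu(3H+v\cdot\nabla_vH)$. We have $\jp v^2|\nabla_vH|\le\jp v^4H+|\nabla_v\sqrt H|^2$. So \eqref{eq:bath}, \eqref{eq:energy} and \eqref{eq:entropy} complete the proof of \eqref{eq:ent1}.

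\step{4}{The second bound on the Fisher information}

Write $\nabla_vh=h\nabla\log G+\zeta(\nabla_vf-f\nabla\log G)$. The elementary inequality $z\Phi'(z)^2\le6\Phi(z)/\theta$ says that $\zeta^2/h\le6/(\theta f)$ on $E$. Hence
\[
|\nabla_v\sqrt h|^2\le\frac C\theta\Big(|\nabla_v\sqrt f|^2+\frac f{\sigma^2}\Big)\one_E .
\]
Since $I(H)\le I(h)+CU$, the bound \eqref{eq:ent2} follows from \eqref{eq:small}.
\end{proof}

\section{Free Flight Lemma}\label{sec:flight}

This section shows that a sufficiently small gas cannot hold itself together. Here $U$ is the mass of the gas integrated in time, $\sigma$ is the velocity scale below which it is smooth, and $\Lambda$ is a large number which absorbs the losses of Lemma~\ref{lem:entropy}. The conclusion is that all but a small fraction of the gas lies below a function of $v$ which is small enough to be added to a barrier.

\begin{proposition}[Free Flight Lemma]\label{prop:flight}
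Let $\Lambda\ge1$, $U>0$ and $r\le\sigma^2\le1$. Let $\B''\subset\B'$ be concentric balls whose radii differ by at least $r/\Lambda$. Let $H\ge0$ have the regularity and decay of a strong solution, and solve \eqref{eq:Heq} in $\B'\times\R^3$ with
\begin{equation}\label{eq:flighthyp}
\int_{\B'}\mom H3\le\Lambda U,\qquad
\int_{\B'}\Big(\mom Hq+\mom S1+D(H)\Big)\le\frac{\Lambda U}r,\qquad
\int_{\B'}I(H)\le\frac{\Lambda U}{\sigma^2}.
\end{equation}
Suppose that
\begin{equation}\label{eq:thin}
U\,r^{-3}\,\sigma^{-11/3}\le\Lambda^{-60}.
\end{equation}
Then there is a function $P\in\Cone_\sigma$ with
\[
[P]\le C\Lambda^{-3}\qquad\text{and}\qquad\int_{\B''}\int(H-P)_+\,dv\le C\Lambda^{-3}U .
\]
\end{proposition}

The proof has four steps. We first discard the particles which are very fast or very concentrated, and let the others evolve without collisions. We then bound the distance between $H$ and this free gas by the geometric mean of two quantities: the entropy dissipation, and the number of balanced collisions met by the free gas. The third step counts these collisions, by \eqref{eq:serre} at the start of the flight and by \eqref{eq:morawetz} once the free gas has begun to spread. The exponent $11/3$ comes from matching the two counts. The last step reads off $P$ from the free gas.

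\begin{proof}
Choose smooth cutoffs $\chi,\tilde\chi$ with values in $[0,1]$, supported in $\B'$, and with gradients at most $C\Lambda/r$, such that $\chi=1$ on $\B''$ and $\tilde\chi=1$ on the support of $\chi$. Let $h=\chi H$ and $\tilde h=\tilde\chi H$. The terms $\Delta_vH$ and $Q(H,H)$ carry no mass or momentum. So Lemma~\ref{lem:conservation} applies to both $h$ and $\tilde h$, with
\[
N=C\Lambda^2U/r .
\]
Throughout this proof, $\norm\cdot$ is the norm of $L^1(\R\times\R^3\times\R^3)$. We have
\begin{equation}\label{eq:heq}
(\T-\nu\Delta_v)h=\chi\,Q(H,H)+S_h,\qquad\norm{S_h}\le N .
\end{equation}
Fix the parameters
\[
\eps=\Lambda^{-4}\sigma,\qquad \tau=\Lambda^{-8}r,\qquad R=\Lambda^2,\qquad A=\Lambda^{35}\,Ur^{-4}\sigma^{-9}.
\]
Note that $\tau\le\eps^2\le1$.

\step{1}{The free gas}

Let $\underline h=\min(h,A)\,\one_{\{|v|\le R\}}$. By \eqref{eq:higher},
\[
\iiint h^{17/15}\le C\Lambda^{5/3}\,U\,\big(Ur^{-4}\sigma^{-9}\big)^{2/15}=C\Lambda^{-3}UA^{2/15}.
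\]
Also $\norm{h\one_{\{|v|>R\}}}\le R^{-3}\Lambda U$, and $\norm{\nabla_vh}\le2\Lambda U/\sigma$ by the Cauchy--Schwarz inequality. Let $\gamma_\eps*$ denote convolution in $v$ with the centered Gaussian of covariance $\eps^2\,\mathrm{Id}$. We conclude that
\begin{equation}\label{eq:initial}
\norm{h-\underline h}+\norm{h-\gamma_\eps*h}\le C\Lambda^{-3}U .
\end{equation}

For $0\le s\le\tau$, let $g_s(t)$ be the value at time $t$ of the solution of $(\T-\nu\Delta_v)g=0$ which starts from $\gamma_\eps*\underline h(t-s)$ at time $t-s$. For $s>0$ it is given by
\[
g_s(t,x,v)=\iint\Gamma_s(x-x_0-sv_0,\ v-v_0)\,\underline h(t-s,x_0,v_0)\,dv_0\,dx_0 .
\]
Here $\Gamma_s(y,w)$ is the centered Gaussian density under which the three pairs $(y_i,w_i)$ are independent, each with covariance matrix
\[
\begin{pmatrix}s^2\eps^2+\frac23\nu s^3&s\eps^2+\nu s^2\\ s\eps^2+\nu s^2&\eps^2+2\nu s\end{pmatrix}.
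\]
Since $s\le\eps^2$, the variances of $y_i$ and $w_i$ are comparable to $s^2\eps^2$ and $\eps^2$. After a further convolution with $\gamma_\eps$ in $w$, the determinant of this matrix is at least $s^2\eps^4$. Hence
\begin{align}
\int\Big(1+\frac{|w|}\eps\Big)\Gamma_s(y,w)\,dw&\le\frac C{(s\eps)^3}\Big\langle\frac y{s\eps}\Big\rangle^{-3},\label{eq:kernel1}\\
(\gamma_\eps*\Gamma_s)(y,w)&\le\frac C{s^3\eps^6}\,e^{-c|w|^2/\eps^2}\le\frac{C\sigma^3}{s^3\eps^6}\,\varphi_\sigma(w).\label{eq:kernel2}
\end{align}
From $\underline h\le A\one_{\{|v|\le R\}}$ we also get
\begin{equation}\label{eq:gbound}
g_s\le CAe^{-(|v|-R)_+}.
\end{equation}

\step{2}{Comparison with the free gas}

Define
\[
\Z(s):=\int_{\R^4}\iiint|v-v_*|\,\min\big(g_s\tilde h_*,\ \tilde h'\tilde h'_*\big)\,d\omega\,dv_*\,dv .
\]
For a fixed starting time $t_0$, apply Kato's inequality to $s\mapsto g_s(t_0+s)-h(t_0+s)$, using \eqref{eq:heq}. Then integrate over $t_0\in\R$. For $s_1\le\tau$ the result is
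\begin{equation}\label{eq:kato}
\norm{(g_{s_1}-h)_+}\le\norm{\gamma_\eps*\underline h-h}+\tau N+\int_0^\tau\Big(\iiint_{\{g_s>h\}}\chi\,Q(H,H)_-\Big)\,ds .
\end{equation}
Write $X=HH_*$ and $X'=H'H'_*$. Then $Q(H,H)_-\le\iint B\,(X-X')_+\,d\omega\,dv_*$, and
\[
(X-X')_+\le\big(\sqrt X-\sqrt{X'}\big)^2+2\,\big|\sqrt X-\sqrt{X'}\big|\,\sqrt{\min(X,X')} .
\]
On the set $\{g_s>\chi H\}$ we have $\chi^2\min(X,X')\le\min(g_s\tilde h_*,\tilde h'\tilde h'_*)$. By the Cauchy--Schwarz inequality and \eqref{eq:flighthyp}, the inner integral in \eqref{eq:kato} is therefore at most $\Lambda U/r+2\sqrt{\Z(s)\Lambda U/r}$. With \eqref{eq:initial} and the choice of $\tau$, we obtain
\begin{equation}\label{eq:compare}
\sup_{s\le\tau}\,\norm{(g_s-h)_+}\le C\Lambda^{-3}U+2\Big(\frac{\Lambda U}r\Big)^{1/2}\int_0^\tau\sqrt{\Z(s)}\,ds .
\end{equation}

\step{3}{Counting the balanced collisions}

The first count holds for all $s\le\tau$. By \eqref{eq:gbound}, Lemma~\ref{lem:gain}(iii) and \eqref{eq:serre},
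\begin{equation}\label{eq:early}
\Z(s)\le CRA^{2/3}N^{4/3}\le Ca,\qquad a:=\Lambda^{28}\,U^2r^{-4}\sigma^{-6}.
\end{equation}

For the second count, let $2s\le\tau$ and $\rho=s\eps$. We bound the minimum in the definition of $\Z$ by its first entry, and use $|v-v_*|\le|v-v_0|+|v_*-v_0|$ together with \eqref{eq:kernel1}. This gives
\[
\int_s^{2s}\Z\le\frac C{\rho^3}\iiint\underline h(t_0,x_0,v_0)\,J(t_0,x_0,v_0)\,dv_0\,dx_0\,dt_0,
\]
where
\[
J=\int_{t_0+s}^{t_0+2s}\iint\Big\langle\frac{x-x_0-(t-t_0)v_0}\rho\Big\rangle^{-3}\big(\eps+|v_*-v_0|\big)\,\tilde h(t,x,v_*)\,dv_*\,dx\,dt .
\]
The mass of $\tilde h(t)$ is at most $N$, and $|v_0|\le R$ on the support of $\underline h$. So the Cauchy--Schwarz inequality and \eqref{eq:morawetz} show that
\[
J\le\eps sN+C(sN)^{1/2}(\rho RN)^{1/2}\le CsN(\eps R)^{1/2}.
\]
Since $\norm{\underline h}\le\Lambda U$, we arrive at
\begin{equation}\label{eq:late}
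\int_s^{2s}\Z\le\frac{C\Lambda UNR^{1/2}}{\eps^{5/2}s^2}\le\frac{Cb}{s^2},\qquad b:=\Lambda^{14}\,U^2r^{-1}\sigma^{-5/2}.
\end{equation}

By \eqref{eq:early} and \eqref{eq:late}, $\int_s^{2s}\sqrt\Z\le C\min(as^2,b/s)^{1/2}$. Sum this over $s=2^{-i}\tau$, $i\ge1$. The terms decay geometrically on both sides of $s=(b/a)^{1/3}$, so
\[
\int_0^\tau\sqrt{\Z(s)}\,ds\le C\big(a^{1/3}b^{2/3}\big)^{1/2}=C\Lambda^{28/3}\,Ur^{-1}\sigma^{-11/6}.
\]
The last term of \eqref{eq:compare} is thus at most $C\Lambda^{10}U(Ur^{-3}\sigma^{-11/3})^{1/2}$, which by \eqref{eq:thin} is at most $C\Lambda^{-3}U$. Finally $\norm{g_s}=\norm{\underline h}$, so $\norm{g_s-h}=2\norm{(g_s-h)_+}+\norm{h-\underline h}$. We have proved that
\begin{equation}\label{eq:free}
\norm{g_s-h}\le C\Lambda^{-3}U\qquad\text{for all }s\le\tau .
\end{equation}

\step{4}{A majorant depending only on $v$}

Let
\[
\bar g:=\frac2\tau\int_{\tau/2}^\tau\gamma_\eps*g_s\,ds .
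\]
By \eqref{eq:initial} and \eqref{eq:free}, $\norm{h-\bar g}\le C\Lambda^{-3}U$. By \eqref{eq:kernel2},
\[
\bar g(t,x,v)\le P(v):=\frac{C\sigma^3}{\tau^4\eps^6}\Big(\varphi_\sigma*\int_{\R^4}h\Big)(v).
\]
Hence $\norm{(h-P)_+}\le C\Lambda^{-3}U$, and $h=H$ over $\B''$. The function $P$ lies in $\Cone_\sigma$. By \eqref{eq:flighthyp} we have $[\int_{\R^4}h]\le2r\Lambda U$, so
\[
[P]\le C\Lambda^{57}\,Ur^{-3}\sigma^{-3}\le C\Lambda^{-3}.
\]
The last inequality uses \eqref{eq:thin} and $\sigma\le1$.
\end{proof}

\section{De Giorgi Lemma}\label{sec:DG}

We can now pass from the integral bound \eqref{eq:small} to a pointwise one. Given $d\in(23/6,4)$, set
\begin{equation}\label{eq:exponents}
\alpha:=d-\frac{23}6,\qquad \eta:=\frac\alpha{300},\qquad m:=\frac8\eta .
\end{equation}
The exponent $q\ge0$ is arbitrary in this section.

\begin{proposition}[De Giorgi Lemma]\label{prop:DG}
There is a universal $r_0>0$ with the following property. If $r\le r_0$ and $f$ is a strong solution in $\B_r$ satisfying \eqref{eq:small}, then
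\[
f(t,x,v)\le G(v)\qquad\text{for almost all }(t,x,v)\in\B_{r/2}\times\R^3,
\]
where $G$ is a positive function with
\begin{equation}\label{eq:G}
|\nabla\log G|\le r^{-1/2},\qquad r\mom G3+r^2\mom Gq\le1 .
\end{equation}
In particular, on $\B_{r/2}$ we have $f\le Cr^{-5/2}\jp v^{-3}$ and $\int\jp v^3f\,dv\le1/r$.
\end{proposition}

Each round of the iteration applies Lemma~\ref{lem:entropy} to the excess over the current barrier, and then adds to the barrier the function $P$ of Proposition~\ref{prop:flight}. While the excess is larger than $r^{d+1}$, its Fisher information is controlled by that of $f$, through \eqref{eq:ent2}. Afterwards it is controlled by the entropy inequality. Condition \eqref{eq:thin} is hardest to meet at the transition, and this is where $d>23/6$ is needed.

\begin{proof}
For $k\ge0$ define
\[
\theta_k=2^{-k-5},\qquad U_k=r^{d(1+\eta)^k},\qquad \Lambda_k=U_k^{-\eta},\qquad \sigma_k^2=\max\big(U_kr^{-d},\,r\big).
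\]
Thus $U_{k+1}=U_k/\Lambda_k$, and $\sigma_k$ is nonincreasing with $\sigma_0=1$. Let $\B^k$ be the ball of radius $r(\frac12+4\theta_k)$ concentric with $\B_r$. The radii of $\B^k$ and $\B^{k+1}$ differ by $2\theta_kr$.

\step{1}{The size of the parameters}

The sequence $\Lambda_k$ grows doubly exponentially. Given any universal $C_2\ge1$, we can therefore choose $r_0$ so small that
\begin{equation}\label{eq:absorb}
C_2\,\theta_k^{-1}\log(1/U_k)\le\Lambda_k^{1/2}\qquad\text{for all }k\ge0\text{ and }r\le r_0 .
\end{equation}
We take $C_2$ large compared with the constants of Lemma~\ref{lem:entropy} and Proposition~\ref{prop:flight}.

We claim that
\begin{equation}\label{eq:think}
U_k\,r^{-3}\sigma_k^{-11/3}\le U_k^{\alpha/(d+1)}\le U_k^{\alpha/5}=\Lambda_k^{-60}.
\end{equation}
If $U_k\ge r^{d+1}$, the left side equals $r^{d-3}\sigma_k^{-5/3}$. This is at most $r^{d-3-5/6}=r^\alpha\le U_k^{\alpha/(d+1)}$. If $U_k\le r^{d+1}$, the left side equals $U_kr^{-29/6}$. This is at most $U_k^{1-29/(6(d+1))}=U_k^{\alpha/(d+1)}$. The claim follows.

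\step{2}{The recursion}

We construct an increasing sequence of $(\sigma_k,\theta_k)$-barriers $G_k$ such that
\begin{equation}\label{eq:induction}
\int_{\B^k}\int f\,\one_{\{f>G_k\}}\,dv\le U_k,\qquad
[G_k]\le\Big(\frac14+\sum_{i<k}\theta_i\Big)\prod_{i<k}(1+\theta_i)^3 .
\end{equation}
The last expression is always less than $\frac5{16}e^{3/16}<\frac12$. To begin, let $G_0$ be the barrier which Lemma~\ref{lem:barrier} produces from $P_0$. Then \eqref{eq:induction} holds for $k=0$, by \eqref{eq:small}.

Suppose that $G_k$ has been constructed. Apply Lemma~\ref{lem:entropy} with $\B=\B^k$, and with $\B'$ the ball halfway between $\B^k$ and $\B^{k+1}$. Since $U_k^{-4/m}=\Lambda_k^{1/2}$, the bound \eqref{eq:absorb} gives $C_2\lambda\le\Lambda_k$. The resulting function $H$ therefore satisfies \eqref{eq:flighthyp} with $U=U_k$, $\Lambda=\Lambda_k$ and $\sigma=\sigma_k$. For the bound on $I(H)$ we use \eqref{eq:ent1} when $\sigma_k^2=r$, and \eqref{eq:ent2} when $\sigma_k^2=U_kr^{-d}$.

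By \eqref{eq:think} and $\theta_k\ge1/\Lambda_k$, Proposition~\ref{prop:flight} applies with $\B''=\B^{k+1}$. It gives $P\in\Cone_{\sigma_k}$ with $[P]\le C\Lambda_k^{-3}\le\theta_k$. Set
\[
P_{k+1}:=(1+\theta_k)\big((1+\theta_k)G_k+P\big).
\]
This function lies in $\Cone_{\sigma_k}\subset\Cone_{\sigma_{k+1}}$, and $[P_{k+1}]\le(1+\theta_k)^2([G_k]+\theta_k)\le1/2$. Lemma~\ref{lem:barrier} provides a $(\sigma_{k+1},\theta_{k+1})$-barrier $G_{k+1}\ge P_{k+1}$ which satisfies the second bound in \eqref{eq:induction}.

It remains to check the first bound. Where $f>G_{k+1}$, we have
\[
f\le(H-P)_++P+(1+\theta_k)G_k\le(H-P)_++\frac f{1+\theta_k},
\]
and so $f\le2\theta_k^{-1}(H-P)_+$. Hence
\[
\int_{\B^{k+1}}\int f\,\one_{\{f>G_{k+1}\}}\,dv\le C\theta_k^{-1}\Lambda_k^{-3}U_k\le U_{k+1}.
\]

\step{3}{The limit}

The barriers increase to a function $G$. It satisfies \eqref{eq:G}, because $\sigma_k^2\ge r$ and $[G_k]\le1$. Since $U_k\to0$, \eqref{eq:induction} shows that $f\le G$ almost everywhere on $\B_{r/2}\times\R^3$. Finally, $G(v)$ is comparable to its average over the ball of radius $\sqrt r$ around $v$. So $G(v)\le Cr^{-3/2}\jp v^{-3}\mom G3\le Cr^{-5/2}\jp v^{-3}$.
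\end{proof}

\section{Partial H\"older Continuity}\label{sec:holder}

We now deduce Theorem~\ref{thm:main}. The construction of the solution follows DiPerna and Lions \cite{dl88}, and the covering argument is the usual one from \cite{scheffer,ckn}. In this section $Q$ is again the untruncated operator, and constants may depend on $f_0$ and on the length of the time interval.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m$ be given by \eqref{eq:exponents}. We may assume that $f_0\ne0$.

\step{1}{Construction of the solution}

Choose data $f_{0,j}\to f_0$ in $L^1$, with the same mass as $f_0$, with bounded energy and entropy, and such that $f_{0,j}/\mu$ lies between two positive constants depending on $j$. Let $f_j$ be the strong solutions of Lemma~\ref{lem:approx}. They solve the equation with the kernel \eqref{eq:B}, where
\begin{equation}\label{eq:beta}
\beta=\Big(1+\frac1j\int f_j\,dv\Big)^{-1}\one_{\{|v|^2+|v_*|^2\le j\}} .
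\end{equation}
Test that equation with $1$, $\jp v^2$ and $\log(f_j/\mu)$, and compute as in Step 3 of Lemma~\ref{lem:entropy}. We find that the mass is conserved and that, for every $t_1>0$,
\begin{equation}\label{eq:global}
\sup_{t\le t_1}\iint f_j\big(\jp v^2+|\log f_j|\big)\,dv\,dx+\int_0^{t_1}\!\!\int_{\Torus^3}\Big(\mom{f_j}{q+2}+I(f_j)+D(f_j)\Big)\,dx\,dt\le C
\end{equation}
uniformly in $j$.

Each $f_j$ satisfies \eqref{eq:renorm} with equality, for its own kernel. The right side is bounded in $L^1_{\rm loc}$ by \eqref{eq:global}. For the loss term this is because $zb'(z)$ is bounded. For the gain term we also use $X'\le2X+2(\sqrt{X'}-\sqrt X)^2$. By the hypoellipticity of $\T-\nu\Delta_v$, a sequence which is bounded in $L^1_{\rm loc}$, together with its velocity gradient and its image under this operator, is relatively compact in $L^1_{\rm loc}$ (see \cite{dl88}). Thus a subsequence of $b(f_j)$, and hence of $f_j$, converges almost everywhere. Call the limit $f$. By \eqref{eq:global} and Vitali's theorem, $\jp v^{q+1}(f_j-f)\to0$ in $L^1$ on bounded time intervals.

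We can now pass to the limit in \eqref{eq:renorm}. The term $-b''(f_j)|\nabla_vf_j|^2=\eps|\nabla_vb(f_j)|^2$ is lower semicontinuous. So is the gain term, by Fatou's lemma in the variables $(t,x,v,v_*,\omega)$. All other terms converge in the sense of distributions, once we write $b'(f_j)\,v\cdot\nabla_vf_j=v\cdot\nabla_vb(f_j)$. Hence $f$ is a renormalized solution with datum $f_0$.

\step{2}{Regular points}

Because $q\ge m$, the functions $I(f_j)+\mom{f_j}m$ are locally bounded in $L^1_{t,x}$, by \eqref{eq:global}. This is the only place where we use $q\ge m$. Along a further subsequence they converge weakly to a Radon measure $\mathfrak e$ on $(0,\infty)\times\Torus^3$.

Consider a closed ball $\overline\B_r\subset\{t>0\}$ with $r\le r_0$ and $\mathfrak e(\overline\B_r)<r^d$. Then $f_j$ satisfies \eqref{eq:small} for all large $j$. By Proposition~\ref{prop:DG}, $f_j\le G^j(v)$ on $\B_{r/2}\times\R^3$, where $G^j$ satisfies \eqref{eq:G}. By the Arzel\`a--Ascoli theorem and Fatou's lemma, $f\le G(v)$ there, for a bounded function $G$ with $|\nabla G|\le r^{-1/2}G$ and $[G]\le1$.

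On $\B_{r/2}$ the moments $\mom{f_j}3$ are uniformly bounded, and $\mom{f_j-f}1\to0$ in $L^1$. So the collision terms converge to $Q(f,f)$ in $L^1$, and $f$ solves \eqref{eq:main} in the sense of distributions. Write the equation as
\[
\T f=\nu\Delta_vf+\nu\,v\cdot\nabla_vf+F,\qquad F=3\nu f+\J f+Q(f,f).
\]
The function $Q^+(G,G)$ is integrable, and its values on any ball of radius $\sqrt r$ are comparable. It is therefore bounded, and so $F$ is locally bounded. Also $\nabla_vf=2\sqrt f\,\nabla_v\sqrt f$ is square integrable. Bounded weak solutions of a kinetic Fokker--Planck equation with bounded drift and bounded source are locally H\"older continuous \cite{gimv}. We conclude that the center of $\B_r$ is a regular point.

\step{3}{The size of the singular set}

Let $\Sigma_0$ be a compact subset of $\Sigma$, and let $r$ be small. By Step 2, every closed ball of radius $r$ centered in $\Sigma_0$ has $\mathfrak e$-measure at least $r^d$. A maximal disjoint family of such balls therefore has at most $Cr^{-d}$ members, with $C$ independent of $r$. The concentric balls of radius $3r$ cover $\Sigma_0$. This is the asserted covering bound, and it implies that $\Sigma$ has Hausdorff dimension at most $d$.
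\end{proof}

\appendix
\section{A Technical Lemma}\label{sec:appendix}

For completeness we construct the approximate solutions used in Section~\ref{sec:holder}. The normalization in \eqref{eq:beta} is that of DiPerna and Lions.

\begin{lemma}\label{lem:approx}
Let $j\ge1$, and let $f_{0,j}/\mu$ lie between two positive constants on $\Torus^3\times\R^3$. Then \eqref{eq:main}, with the kernel given by \eqref{eq:B} and \eqref{eq:beta}, has a global strong solution $f_j$ with datum $f_{0,j}$. On bounded time intervals, $u=f_j/\mu$ lies between two positive constants and $\nabla_vu\in L^2(\mu\,dv\,dx\,dt)$.
\end{lemma}

\begin{proof}
Consider first the linear problem
\[
\T u+\lambda u=\nu(\Delta_vu-v\cdot\nabla_vu)+\int K\,\mu(w)\,[u(w)-u(v)]\,dw+F,
\]
with a constant $\lambda\ge0$, a bounded source $F$ and a bounded initial value. If $K$ is bounded, the integral term is a bounded Markovian perturbation of the kinetic Fokker--Planck semigroup. There is then a solution which obeys the maximum principle and the energy estimate in $L^2(\mu)$. Both bounds are independent of $K$. Replacing $K$ by $\min(K,i)$ and taking a weak limit as $i\to\infty$, we obtain such a solution in general.

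For bounded $u$, the integral term is $O(\jp v^q)$ and so lies in $L^2(\mu)$. The energy identity is then justified by mollifying in $(t,x)$, and it gives uniqueness. Moreover $(\T-\nu\Delta_v)u\in L^2_{\rm loc}$. By Bouchut's maximal regularity estimate \cite{bouchut}, $\T u$ and $\nabla_v^2u$ separately lie in $L^2_{\rm loc}$.

Now let $\mathcal N(u)=\mu^{-1}Q(\mu u,\mu u)$, where $\beta$ is computed from $f=\mu u$ by \eqref{eq:beta}. Only velocities with $|v|^2\le j$ are involved. So $\mathcal N$ is locally Lipschitz on the nonnegative functions of $L^\infty$, and $\mathcal N(u)\ge-C_ju$. For the upper bound, use \eqref{eq:carleman} with the roles of $v$ and $v_*$ exchanged, together with the inequality $2f'f'_*\le\frac{|y|}{|z|}(f')^2+\frac{|z|}{|y|}(f'_*)^2$. The gain term is then at most
\[
4\Big(1+\frac1j\int f\Big)^{-1}\int f(v+y)^2\int_{y^\perp\cap\{|z|\le2\sqrt j\}}\frac{dz}{|z|}\,dy\le C_j\norm f_{L^\infty}.
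\]
Hence $\mathcal N(u)\le C_j\norm u_{L^\infty}$. The contraction principle, applied with $\lambda=C_j$ and $F=\mathcal N(u)+C_ju\ge0$, gives a local solution. By the maximum principle,
\[
e^{-C_jt}\inf u(0)\le u(t)\le e^{C_jt}\sup u(0),
\]
so the solution is global.
\end{proof}

\end{document}
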